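\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Heis}{\mathrm{Heis}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
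\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\one}{\mathbf{1}}

\title{The shape of ideal classes of order five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the CM points of the ideal classes of order $5$ equidistribute on the modular surface when imaginary quadratic fields are ordered by discriminant. This is the case $k=5$ of a conjecture of Hough, previously known for $k=3$. Moreover, the shapes of a class and of its square become independent, and an analogous statement holds for real quadratic fields. The cuspidal and Eisenstein Weyl sums are transformed into averages of theta functions of genus two, which cancel by an entropy argument.
\end{abstract}

\maketitle

\section{Introduction}

An ideal of an imaginary quadratic field is a lattice in $\mathbb{C}$. Its shape depends only on its class $c$, and is the CM point $z_c$ on the modular surface $\mathcal F=\SL_2(\Z)\backslash\mathbb H$. Hough \cite{H19a} conjectured that for each odd $k>1$ the shapes of the classes of order $k$ equidistribute, with an average of one such class per field. For $k=3$ these classes are described by binary cubic forms. The problem is then a companion to that of the shape of cubic fields, whose cuspidal and Eisenstein Weyl sums are studied in \cite{H19b} and \cite{HL24}. For larger $k$ there is no known prehomogeneous vector space to work with. This article settles the case $k=5$, in a stronger form.

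Let $\cD^\pm(X)$ be the set of discriminants $D$ of quadratic fields with $0<\pm D\le X$, and let $dz$ be the invariant probability measure on $\mathcal F$.

\begin{theorem}\label{main}
For every bounded continuous function $F$ on $\mathcal F\times\mathcal F$,
\[
\lim_{X\to\infty}\frac1{|\cD^-(X)|}\sum_{D\in\cD^-(X)}\ \sum_{\substack{c\in\Cl(D)\\ c\text{ of order }5}}F(z_c,z_{c^2})=\int F(z,z')\,dz\,dz'.
\]
\end{theorem}

Hough's conjecture for $k=5$ is the case in which $F$ depends on one variable.

To include real fields, let $K^1$ be the group of elements of norm one in $K=\Q(\sqrt D)$, and put
\[
\cS(D)=\{\sigma\in K^1:(\sigma)=\fb^5\text{ for some fractional ideal }\fb\}/(K^1)^5 .
\]
The map $\sigma\mapsto[\fb]$ is onto $\Cl(D)[5]$, and its kernel is the group of units of norm one modulo fifth powers. This kernel is trivial for $D<0$ and has order $5$ for $D>0$. Let $L_\sigma\in\cX=\SL_2(\Z)\backslash\SL_2(\R)$ be the lattice $\sigma^{-1/5}\fb\subset K\otimes\R$, rescaled to covolume one. For $D<0$ it is defined up to a rotation, and its shape is $z_{[\fb]}$. For $D>0$ there is no ambiguity. We give $\cX$ its Haar probability measure.

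\begin{theorem}\label{real}
For every bounded continuous function $F$ on $\cX\times\cX$,
\[
\lim_{X\to\infty}\frac1{|\cD^+(X)|}\sum_{D\in\cD^+(X)}\ \sum_{1\ne\sigma\in\cS(D)}F(L_\sigma,L_{\sigma^2})=5\int F(L,L')\,dL\,dL'.
\]
\end{theorem}

The total masses agree with the Cohen--Lenstra heuristics \cite{CL84}: taking $F=1$ gives the averages $2$ and $6/5$ for $|\Cl(D)[5]|$. Our method gives no rate of convergence, and it does not apply to $k\ge7$.

The proof begins by marking a primitive vector in each of the two lattices. The marked pairs are the integral points of a variety of dimension five, which fibres over pairs of integers $(a,b)$ with fibres $\Z^3$. Poisson summation in one variable leaves binary theta sums. Square root cancellation in these sums gives an error as large as the main term, so a further gain is needed.

After a change of polarization, the theta sum of frequency $h$ is governed by $\nu=a/b \bmod h$. The error becomes a correlation between a function of the planar lattice $a\equiv\nu b\bmod h$ and a theta function of genus two. The substitutions $\nu\mapsto t^2\nu$ make the limiting joint distribution invariant under a diagonal group of rank three. Only the distribution of the planar lattice is known, but its entropy suffices to force additional invariance, and this invariance kills the correlation.

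The cuspidal spectrum requires more than the Eisenstein spectrum. A Poincar\'e series couples the two factors through a Heisenberg translation, and we must show that this coupling does not degenerate.

\subsection{Related work}
The CM points of the full class group equidistribute by Duke's theorem \cite{D88}. The average number of classes of order $3$ was found by Davenport and Heilbronn \cite{DH71}. Hough \cite{H19a} proved his conjecture for $k=3$. For $k=5$, building on \cite{S00}, he proved equidistribution in the part of the cusp between the heights $X^{1/6+\epsilon}$ and $X^{3/10-\epsilon}$. Heath-Brown and Pierce \cite{HBP17} bounded the total number of classes of order $5$ by $X^{5/4+\epsilon}$. For moments over function fields see \cite{EVW16}, and for shapes of number fields see \cite{T97,BH16}.

Our parametrization is modelled on Bhargava's composition laws \cite{B04}. We treat theta sums as functions on a homogeneous space, as in Marklof \cite{M99}. The invariance of rational points on horospheres under a diagonal group is used in \cite{EMSS16,ELS21}. Lemma \ref{rigid} adapts the argument of Katok and Spatzier \cite{KS96} along isometric directions, together with the entropy comparison of Einsiedler and Lindenstrauss \cite{EL19}. The joinings theorem of \cite{EL19} does not apply here, since one of our marginals is unknown. The separate treatment of integers with too many small prime factors in Proposition \ref{tail} is a device going back to Erd\H{o}s and Hooley.

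\section*{Notation and conventions}

Put $e(x)=e^{2\pi ix}$. Let $\psi=\prod\psi_v$ be the character of $\A/\Q$ with $\psi_\infty(x)=e(-x)$, so that $e(r)=\prod_p\psi_p(r)$ for $r\in\Q$. We write $\tau(n)$, $\omega(n)$ and $\rad n$ for the number of divisors, the number of prime factors and the radical of $n$. Successive minima are denoted $\lambda_i$. Discriminants will have size $T^4$. The following standard facts are used freely.
\begin{itemize}
\item A planar lattice has $O(1+\text{area}/\text{covolume})$ primitive vectors in a symmetric convex body.
\item A binary form of degree at most $d$ which is nonzero modulo $p$ has $O_d(p^{i-\lceil i/d\rceil})$ roots in $\PP^1(\Z/p^i)$.
\item A polynomial of bounded degree in boundedly many variables which is nonzero modulo $p$ vanishes modulo $p^i$ with density $\ll\min(p^{-1},p^{-ci})$, for some $c>0$.
\item Given $A$ and $k$ there is $C$ with $\tau(n)^A\ll\sum_{d\mid n,\,d\le n^{1/k}}\tau(d)^C$; see \cite{La89}.
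\end{itemize}

\section{Review of theta functions}

Let $J$ be the standard symplectic form on $\Q^4$, and let $\Heis$ be its Heisenberg group. The group $\Heis(\A)\rtimes\Mp_4(\A)$ acts on Schwartz functions on $\A^2$ by the Weil representation \cite{W64}. The theta function
\[
\Theta(g;\varphi)=\sum_{x\in\Q^2}(g\varphi)(x)
\]
is left invariant under $\Heis(\Q)\rtimes\Sp_4(\Q)$. The nontrivial element $\zeta$ of the kernel of $\Mp_4\to\Sp_4$ acts by $-1$. To $g\in\Mp_4(\A)$ attach the lattice $\cL(g)=\{w\in\Q^4:wg_p\in\Z_p^4\text{ for all }p\}g_\infty$.

\begin{lemma}\label{weyl}
Uniformly in $u\in\Heis(\A)$ we have $\Theta(ug;\varphi)\ll_\varphi1+\lambda_1(\cL(g))^{-1}$.
\end{lemma}

\begin{proof}
By Poisson summation, $|\Theta(ug;\varphi)|^2\le\sum_{w\in\Q^4}|\langle(wg,0)\varphi,\varphi\rangle|$. The summand is a Schwartz function of $wg$. The lattice is self-dual, so $\lambda_3\gg1$, and the sum is $\ll1+\lambda_1^{-2}$.
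\end{proof}

For a linear map $A:\R^2\to\R^4$, let $V(A)$ be the smallest rational subspace such that $A$ is the sum of a rational map and a map into $V(A)$. Regard $A$ as an element $\sum v_i\otimes e_i$ of $\Q^4\otimes_\Q(\R^2/\Q^2)$. Then $V(A)$ is isotropic exactly when $\sum J(v_i,v_j)\,e_i\wedge e_j=0$. Consequently, if $V(A_1)$ is not isotropic, then $V(A_1+rA_2)$ is isotropic for at most two rational numbers $r$.

\begin{lemma}\label{nil}
Let $n(\xi)=(A\xi,B(\xi))\in\Heis(\A)$, where $A$ is linear and $B$ is a quadratic form on $\A^2$. Suppose that $V(A_\infty)$ is not isotropic. Then for $W\in C_c(\R^2)$ and every coset $\mathcal C$ of a lattice in $\Q^2$,
\[
\lim_{L\to\infty}L^{-2}\sum_{\xi\in\mathcal C}W(\xi/L)\,\Theta(n(\xi)g;\varphi)=0 .
\]
\end{lemma}

\begin{proof}
After subdividing $\mathcal C$, the finite components act in a constant way, and we have a polynomial sequence in a real Heisenberg nilmanifold. By Leibman's theorem \cite{Le05}, after a further subdivision the sequence is well distributed in an orbit of a closed connected subgroup. This subgroup projects onto $V(A_\infty)$, so it contains the centre. The centre acts on $\Theta$ by a nontrivial character.
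\end{proof}

\section{Torsion classes and tuples}

A \emph{tuple} is a solution $(a,b,u,v,z,z',y,y')$ of
\begin{equation}\label{tuple}
uv=zb^2-z'a^2,\qquad u^2-za^2=yb,\qquad v^2-z'b^2=y'a .
\end{equation}
Let $\cY(R)$ be the set of \emph{primitive} tuples over a ring $R$, those with $aR+bR=R$. Where $b$ is invertible, $(a,b,u,v,y')$ are free coordinates. Where $a$ is invertible, so are $(a,b,u,v,y)$. The form
\[
\Omega=\frac{da\,db\,du\,dv\,dz}{a^3b}
\]
is regular and nowhere zero on $\cY$. Put
\[
t=\frac z{a^3b},\qquad Q_a=\frac{uv}{a^3b^3}+\frac{v^2}{ab^5},\qquad Q_b=\frac{u^2}{a^5b},
\]
so that $y'=b^5(Q_a-t)$ and $y=a^5(Q_b-t)$. For coprime nonzero $a,b$, let $Q^{(p)}=Q_a$ if $p\nmid b$ and $Q^{(p)}=Q_b$ if $p\mid b$. The integral tuples above $(a,b)$ are given by $u,v\in\Z$ and
\begin{equation}\label{fibre}
t\in Q^{(p)}(u,v)+\Z_p\quad\text{for all }p .
\end{equation}
Equivalently $t\in Q(u,v)+\Z$, where $Q=Q_{a,b}$ is a rational quadratic form congruent to each $Q^{(p)}$ modulo $\Z_p$.

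The functions
\begin{gather*}
x_1=\frac{z'u+zv}b=\frac{zbu-vy}{a^2},\qquad x_2=\frac{z'u-zv}a=-\frac{uy'+z'av}{b^2},\\
D=\frac{x_1^2-4z^2z'}{a^2}=\frac{x_2^2-4zz'^2}{b^2}
\end{gather*}
are regular on $\cY$. In the quadratic algebra $E$ obtained by adjoining $\sqrt D$, write $N$ for the norm and $[\xi]=(\xi-\bar\xi)/\sqrt D$. The order $O_D$ consists of the $\xi$ with $N\xi$ and $[\xi]$ integral. The elements $\beta_1=(x_1+a\sqrt D)/2$ and $\beta_2=(x_2+b\sqrt D)/2$ have norms $z^2z'$ and $zz'^2$. The four elements
\begin{equation}\label{four}
\beta_1\beta_2/z',\qquad\bar\beta_1\beta_2/z,\qquad\beta_1^2\beta_2/z'^2,\qquad\bar\beta_1\beta_2^2/z^2
\end{equation}
have norms $z^3z',\ zz'^3,\ z^5,\ z'^5$ and brackets $u,\ v,\ y,\ -y'$.

\begin{lemma}\label{flags}
Over a field of characteristic zero, every tuple with $abzz'D\ne0$ is given by
\[
z=N\alpha,\qquad z'=N\alpha',\qquad\beta_1=\alpha^2\bar\alpha',\qquad\beta_2=\alpha\alpha'^2/\sigma,
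\]
with $\alpha,\alpha'\in E^\times$ and $\sigma\in E^1$. The triple is unique up to $(\sigma,\alpha,\alpha')\mapsto(\eta^5\sigma,\eta\alpha,\eta^2\alpha')$, $\eta\in E^1$, and every triple gives a tuple. Moreover $\Omega=\pm\frac52\,dD\,d\alpha\,d\alpha'$, where $d\alpha$ is the area form giving $O_D$ covolume one.
\end{lemma}

\begin{proof}
One may take $\alpha=\beta_2/z'$ and $\bar\alpha'=\beta_1/\alpha^2$. Uniqueness and the converse are immediate. The last identity is algebraic, so we check it for $D=-4d^2<0$ and $\sigma=1$. Put $r=|\alpha|$, $r'=|\alpha'|$, $A=\arg\beta_1$ and $B=\arg\beta_2$. Then
\[
d\cdot(a,b,u,v)=\bigl(r^2r'\sin A,\ rr'^2\sin B,\ r^3r'\sin(A+B),\ rr'^3\sin(B-A)\bigr).
\]
The Jacobian of the logarithms of $a,b,u,v$ with respect to $(\log r',\log d,A,B)$ is $\pm2\sin^2A/(\sin(A+B)\sin(B-A))$. Hence $\Omega=\pm4r^2r'^2\,d\log r\;d\log r'\;d\log d\;dA\,dB$. Now use $dA\,dB=5\,d\arg\alpha\;d\arg\alpha'$.
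\end{proof}

\begin{lemma}\label{ideals}
Given a primitive tuple over $\Z$ or $\Z_p$ with $abzz'D\ne0$, the spans
\[
\fb=\langle\alpha,\bar\alpha\alpha',\sigma\bar\alpha'^2\rangle,\qquad\fb'=\langle\alpha',\alpha^2,\sigma\bar\alpha\bar\alpha'\rangle
\]
are $O_D$-modules with the same covolume as $O_D$, in which $\alpha$ and $\alpha'$ are primitive. They satisfy $\fb^2\bar\fb'\subset O_D$ and $\fb\fb'^2\subset\sigma O_D$. In particular, if $O_D$ is maximal then $\fb'=\fb^2$ and $\fb^5=(\sigma)$.
\end{lemma}

\begin{proof}
Let $\fa=\langle z,\beta_1,\beta_2\rangle$ and $\fa'=\langle z',\bar\beta_1,\beta_2\rangle$. We have $b\beta_1-a\beta_2=zv$ and $b\bar\beta_1+a\beta_2=z'u$. The elements \eqref{four} are integral, so the norm is divisible by $z$ on $\fa$ and by $z'$ on $\fa'$. Thus $\fa$ and $\fa'$ are ideals of index $|z|$ and $|z'|$, in which $z$ and $z'$ are primitive. Multiplying out generators and using \eqref{four} again gives $\fa^2\bar\fa'\subset\beta_1O_D$ and $\fa\fa'^2\subset\beta_2O_D$. Finally, $\fb=\alpha\bar\fa/z$ and $\fb'=\alpha'\bar\fa'/z'$.
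\end{proof}

A \emph{quadruple} $(D,\sigma,\alpha,\alpha')$ consists of a field discriminant $D$, a fixed representative $\sigma$ of a class in $\cS(D)$, and primitive vectors $\alpha\in\fb$, $\alpha'\in\fb^2$, where $(\sigma)=\fb^5$. It gives an integral tuple, and distinct quadruples with $ab\ne0$ give distinct tuples. Write $g=\gcd(a,b)$. Local quadruples are defined in the same way, with $O_D$ a maximal order over $\Z_p$, $\sigma\in O_D^1$ and $\fb=O_D$.

\begin{lemma}\label{gcd}
The number $g$ divides $u,v,y,y'$. Dividing $a,b,u,v,y,y'$ by $g$ gives a primitive tuple of discriminant $g^2D$. For fixed $\alpha$, the vectors $\alpha'$ with $p^i\mid g$ lie in a sublattice of index at least $p^i$.
\end{lemma}

\begin{proof}
Work at a prime with $p^i\mid g$. If $p\nmid zz'$, then $\beta_1,\beta_2$ are units of $\Z_p+p^iO_D$, and hence so are the elements \eqref{four}. In this case $a$ is a primitive linear form in $\alpha'$. If $p\mid zz'$, then $\beta_1,\beta_2\in pO_D$. As $\alpha,\alpha'$ are primitive, this forces $p$ to ramify and $\alpha,\alpha'$ to be uniformizers. Then $i=1$, and the assertions follow from the valuations.
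\end{proof}

Let $\cY_{p,i}\subset\cY(\Z_p)$ be the set of tuples obtained, on division by $p^i$, from local quadruples with $v_p(g)=i$. Let $d_p$ be the measure of the set of $D\in\Z_p$ with $O_D$ maximal, so that $\prod d_p=3/\pi^2$.

\begin{lemma}\label{volume}
Each $\cY_{p,i}$ is compact and open. It is stable under the following two actions of $c\in\Z_p^\times$: multiplication of $a,b,u,v$ by $c$, and
\begin{equation}\label{scaling}
(a,b,u,v,z)\mapsto(ca,cb,c^3u,c^3v,c^4z).
\end{equation}
The set $\cY_{p,0}$ consists of the tuples with $O_D$ maximal, and has volume $1-O(p^{-2})$. Moreover
\[
\sum_{i\ge0}\int_{\cY_{p,i}}|\Omega|_p=|2|_p^{-1}\,d_p\,(1-p^{-2})^2 .
\]
\end{lemma}

\begin{proof}
Division by $p^i$ preserves $\Omega$. By Lemma \ref{flags}, $\cY_{p,i}$ is therefore the image of a compact open set under a local diffeomorphism. The two actions multiply $D$ by $c^{-2}$ and by $c^{10}$, and multiply $\alpha,\alpha'$ by units. The description of $\cY_{p,0}$ follows from Lemma \ref{ideals}.

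For fixed $D$, the distinct classes of $\sigma$ have disjoint images, and each image is covered $|O_D^1[5]|$ times. We have $|O_D^1/(O_D^1)^5|=|5|_p^{-1}|O_D^1[5]|$, and primitive pairs have measure $(1-p^{-2})^2$. This gives the formula. If $p\mid g$, then $p$ divides $y=[\alpha^5/\sigma]$, and $\alpha'$ lies in a proper sublattice. So the terms with $i\ge1$ contribute $O(p^{-2})$.
\end{proof}

It remains to locate the two lattices. Complete $\alpha$ to a basis $\alpha,\alpha_2$ of $\fb$ with $[\bar\alpha\alpha_2]=1$. Then $\alpha_2/\alpha=\vartheta+\sqrt D/(2z)$, where $\vartheta\in\Q/\Z$ is well defined. Define $\vartheta'$ in the same way from $\alpha'\in\fb^2$. The lattices are determined by $(\alpha,\vartheta)$ and $(\alpha',\vartheta')$. For $f_1,f_2\in\Q$ put
\begin{equation}\label{Lp}
l_p=\frac{f_1v}{ab}\quad\text{if }v_p(b)\le v_p(a),\qquad l_p=\frac{f_2u}{ab}\quad\text{otherwise}.
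\end{equation}

\begin{lemma}\label{phase}
For $f_1,f_2\in\Z$ and a quadruple with $ab\ne0$,
\[
e(f_1\vartheta+f_2\vartheta')=e\Bigl(-\frac{f_1x_1}{2az}-\frac{f_2x_2}{2bz'}\Bigr)\prod_pc_p\,\psi_p(l_p).
\]
Here $c_p=1$ for $p\nmid g$, and for fixed $g$ the factor $c_p$ is a locally constant function on $\cY_{p,v_p(g)}$.
\end{lemma}

\begin{proof}
There are integers $r_1,\dots,r_4$ with
\[
\bar\alpha\alpha'=r_1\alpha-a\alpha_2,\quad\sigma\bar\alpha'^2=r_2\alpha-b\alpha_2,\quad\alpha^2=r_3\alpha'+a\alpha_2',\quad\sigma\bar\alpha\bar\alpha'=r_4\alpha'-b\alpha_2'.
\]
Divide by $\alpha$ or $\alpha'$ and take traces. This gives
\[
\vartheta+\frac{x_1}{2az}=\frac{r_1}a=\frac v{ab}+\frac{r_2}b,\qquad\vartheta'+\frac{x_2}{2bz'}=\frac{r_4}b=\frac u{ab}-\frac{r_3}a .
\]
Use $r_2,r_4$ when $v_p(b)\le v_p(a)$, and $r_1,r_3$ otherwise. Their residues modulo $p^{v_p(g)}$ are locally constant.
\end{proof}

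\section{Short vectors and theta sums}

For $w=(j,k,n,m)\in\Z^4$ define the binary cubic forms
\[
E_1=ja^3+2kab^2-nb^3,\qquad E_2=ka^3+2na^2b-mb^3,
\]
with resultant $\Res(w)$. For $\nu\in\PP^1(\Z/h)$, let $\Lambda(h,\nu)$ be the lattice of $w$ for which both forms vanish at $\nu$ modulo $h$. It has index $h^2$, and $h\mid\Res(w)$ for each of its vectors. The alternating form $jm'-mj'+5(kn'-nk')$ is divisible by $h$ on it.

Given $T$ and $s$, use the norm
\[
\|w\|=T^{-1}\max(s^5|j|,\ s|k|,\ s^{-1}|n|,\ s^{-5}|m|),
\]
and let $\ell(h,\nu)$ be the first minimum of $\Lambda(h,\nu)$. The alternating form and Minkowski's second theorem give
\begin{equation}\label{minima}
\lambda_1\lambda_4\asymp h/T^2 .
\end{equation}
Let $\mathbf P_T$ be the measure giving mass $1/(T^2h)$ to each pair $(h,\nu)$ with $h\le T^2$. Its total mass is bounded. It is essential that the next bound has no factor $T^\epsilon$ or $\log T$.

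\begin{proposition}\label{tail}
For $T^{-1/6}\le s\le T^{1/6}$ and $0<\lambda\le1$ we have $\mathbf P_T(\ell\le\lambda)\ll\lambda^{1.01}$.
\end{proposition}

\begin{proof}
The substitution $(j,k,n,m)\mapsto(m,-n,k,-j)$ interchanges the roles of $a$ and $b$, so assume $s\le1$. The first two steps use only $s\ge T^{-0.17}$. Put $\delta=1/100$. Write $w=ew_0$ with $w_0$ primitive in $\Z^4$.

\emph{Step 1: vectors with $\Res(w)=0$.} If $\|w\|\le\lambda$, the coordinates of $w$ are at most $B=\lambda T^{1.85}$. The determinant of the four linear forms in $w$ obtained by evaluating $E_1,E_2$ at $(a,b)$ and at $(a_0,b_0)$ is
\begin{equation}\label{det}
\pm(ab_0-a_0b)^2(a^2b_0^2+3aba_0b_0+b^2a_0^2)^2 .
\end{equation}
Suppose that $E_1,E_2$ have a common rational root $(a_0:b_0)$, in lowest terms. If $w\in\Lambda(h,\nu)$, then \eqref{det} vanishes at $\nu$ modulo $h/(h,e)$. Say $|a_0|\ge|b_0|$, the other case being symmetric. The equations for $w_0$ give $(n,m)\ne0$ and $a_0^3\mid m$, and they give $a_0^3\mid5n$ if $m=0$. So the root has height $\ll(B/e)^{1/3}$.

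Otherwise $E_1,E_2$ share an irreducible quadratic factor. By \eqref{det} its roots satisfy $\nu^2=r\nu+r^2$ with $r\in\Q$, and then $w$ is proportional to $(1,-r^2,r^3,r^5)$.

In both cases, $\nu$ is a root modulo $h/(h,e)$ of a set of forms of degree at most $6$, not all zero modulo any prime. This set depends only on a rational number of height $\ll(B/e)^{1/3}$. For fixed $e$ and a fixed rational number, such pairs $(h,\nu)$ have mass $\ll T^{-2+\epsilon}$. There are $O(B)$ choices, and none unless $B\ge1$. The total is $\ll\lambda T^{-0.14}\ll\lambda^{1.01}$. From now on $\Res(w)\ne0$, so that $(n,m)\neq0$ and $\lambda\ge1/T$.

\emph{Step 2: a bound with logarithmic loss.} At a cost of $O(\lambda^{1.01})$ we assume that
\begin{equation}\label{ordinary}
h\ge\lambda^{1.02}T^2,\qquad h/\rad h\le\lambda^{-1.02}.
\end{equation}
A vector $w$ lies in $\Lambda(p,\nu)$ for at most three $\nu$ if $p\nmid w$. So it lies in $\Lambda(h,\nu)$ for at most $\lambda^{-1.02}3^{\omega(h)}e$ values of $\nu$. The remaining mass is therefore
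\begin{equation}\label{crude}
\ll\lambda^{-2.04}T^{-4}\sum_{\|w\|\le\lambda}e\sum_{h\mid\Res(w)}3^{\omega(h)} .
\end{equation}
The number of our vectors divisible by $e$ is $\ll T^4(\lambda^4e^{-4}+\lambda^3e^{-3}T^{-0.15})$. For $\lambda\le T^{-\delta}$, the divisor bound now completes the proof.

Let $\lambda>T^{-\delta}$. For $2\le Z\le T^\delta$, let $R_Z$ be the part of $\Res(w)$ composed of primes up to $Z$. All sides of our box exceed $T^{0.14}$. The inequality of \cite{La89} thus gives $\sum_w\tau(R_Z)^A\ll\lambda^4T^4(\log Z)^{C}$ for every fixed $A$. Only $O(1)$ primes above $T^\delta$ divide $\Res(w)$. By H\"older's inequality, the $h$ with no prime factor in $(Z,T^\delta]$ contribute to \eqref{crude}
\begin{equation}\label{logloss}
\ll\lambda^{1.96}(\log Z)^C .
\end{equation}
Taking $Z=T^\delta$ proves the proposition for $\lambda\le(\log T)^{-C_0}$, with a suitable $C_0$.

\emph{Step 3: removing the logarithms.} Fix $T_0$ and $s\ge T_0^{-1/6}$. Let $A$ be the supremum of $\lambda^{-1.01}\mathbf P_T(\ell\le\lambda)$ over $\max(T_0^{0.99},T_0\lambda^{200})\le T\le T_0$. It is finite. By Steps 1 and 2, it suffices to prove
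\[
\mathbf P_T(\ell\le\lambda)\ll\lambda^{1.01}+A\lambda^2
\]
in this range when $\lambda$ is small and exceeds $(\log T)^{-C_0}$.

By \eqref{ordinary}, a prime $p>\lambda^{-200}$ divides $h$ at most once. Discard $(h,\nu)$ if, for some such $p\le T^\delta$ dividing $h$, we have $\ell(h/p,\nu)\le p^{-0.51}$. Applying the definition of $A$ at $(T/\sqrt p,\,p^{-0.01})$, the discarded mass is $\ll A\sum_pp^{-1.0101}\ll A\lambda^2$.

Put $K(Y)=\lfloor(\log\log Y)^2\rfloor$. Call $w$ \emph{$Y$-crowded} if more than $K(Y)$ primes $p\le Y$ with $p\nmid h$ divide $\Res(w)$. Let $\lambda^{-200}\le Z<Y\le Y'\le T^\delta$. Consider the remaining pairs for which $h$ has a prime factor in $(Z,Y]$ and $\Lambda(h,\nu)$ has a vector of norm at most $\lambda$ which is not $Y'$-crowded. We claim that their mass is
\begin{equation}\label{removal}
\ll\lambda^{2.98}K(Y')\log Y .
\end{equation}
We claim also that a factor $e^{-K(Y'')}$ is gained if the vector is required to be $Y''$-crowded, where $Y''$ is large and $Y''^{\,4K(Y'')+4}\le Z$.

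Write $h=ph_2$ with $P<p\le2P$, and fix $(h_2,\nu\bmod h_2)$. By \eqref{minima}, the lattice $\Lambda(h_2,\nu)$ has $\lambda_4\ll P^{-0.49}$. So for $d\le(2P)^{1/4}$ prime to $h_2$, it has $\ll\lambda^4T^4h_2^{-2}d^{-4}$ vectors of norm at most $\lambda$ in each class modulo $d$. No nonzero one is divisible by $p$, since $\lambda_1>p^{-0.51}$. A given vector which is not crowded therefore accounts for $O(K(Y'))$ choices of $(p,\nu\bmod p)$. Summing over $h_2\gg\lambda^{1.02}T^2/P$ and over dyadic $P$ proves \eqref{removal}. For the second claim, take $d$ to be a product of $K+1$ primes up to $Y''$ dividing $\Res(w)$, where $K=K(Y'')$. The total density of these classes is at most $(6\log\log Y''+O(1))^{K+1}/(K+1)!\le e^{-K}$.

Now put $Y_0=T^\delta$ and $\log Y_{i+1}=(\log Y_i)^{1/3}$. Let $I$ be the last index with $\log Y_I\ge\lambda^{-3/2}$, or $I=0$ if there is none. By the upper bound sieve, the $h$ in \eqref{ordinary} with no prime factor in $(Z,Y]$ have mass $\ll\log Z/\log Y$. There are three cases.
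\begin{itemize}
\item The vector is $Y_0$-crowded. Inserting the factor $2^{-K(Y_0)}\tau(R_{Y_0})\ge1$ into \eqref{crude} bounds the mass by $O(\lambda^2)$.
\item It is $Y_i$-crowded but not $Y_{i-1}$-crowded, for some $1\le i\le I$. Take $Y''=Y_i$, $Z=Y_i^{4K(Y_i)+4}$ and $Y=Y'=Y_{i-1}$. The sieve and \eqref{removal} give $O(1/\log Y_i)$, which sums to $O(\lambda^{3/2})$.
\item It is not $Y_I$-crowded. Take $Z=\lambda^{-200}$, $Y=\min(\exp\lambda^{-3/2},T^\delta)$ and $Y'=Y_I$. Since $\log Y_I<\lambda^{-9/2}$, the bound \eqref{removal} is $O(\lambda^{1.4})$. The $h$ with no prime factor in $(Z,Y]$ contribute $O(\lambda^{1.4})$, by the sieve if $Y<T^\delta$ and by \eqref{logloss} otherwise.\qedhere
\end{itemize}
\end{proof}

Each $(h,\nu)$ arises from $O(T^2/h)$ coprime pairs with $|a|\ll Ts$ and $|b|\ll T/s$. Summing over such pairs, we obtain
\begin{equation}\label{moment}
\sum_{h\le T^2}\sum_{a,b}\bigl(1+\ell(h,a:b)^{-1}\bigr)^{1.005}\ll T^4 .
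\end{equation}

\begin{lemma}\label{thetasum}
Let $a,b$ be coprime with $|a|\asymp Ts$ and $|b|\asymp T/s$, and let $1\le h\le T^2$. Uniformly over real linear forms $l$ and over translates of a Schwartz function $W$,
\[
\sum_{u,v\in\Z}W\Bigl(\frac u{T^2s^2},\frac{vs^2}{T^2}\Bigr)e\bigl(hQ_{a,b}(u,v)+l(u,v)\bigr)\ll T^2\bigl(1+\ell(h,a:b)^{-1}\bigr).
\]
\end{lemma}

\begin{proof}
The lattice in Lemma \ref{weyl} consists of the vectors $(u/U,v/V,U\xi_1,V\xi_2)$. Here $U=T^2s^2$, $V=T^2s^{-2}$, $u,v\in\Z$ and $\xi\in h\nabla Q(u,v)+\Z^2$. To such a vector attach
\[
w=\Bigl(5b^3\xi_1-\frac{5hv}{a^3},\ \ b^3\xi_2-2a^2b\xi_1-\frac{hu}{a^3},\ \ a^3\xi_1+2ab^2\xi_2-\frac{2hu}{a^2b},\ \ 5a^3\xi_2\Bigr).
\]
Substituting $\xi\in h\nabla Q^{(p)}(u,v)+\Z_p^2$ shows that $w$ is integral at each $p$. Also $E_1(a,b)=-5hv$ and $E_2(a,b)=-5hu$. So the map is an injection into $\Lambda(h,a:b)$, and $\|w\|$ is bounded by a constant times the length of the vector.
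\end{proof}

\section{The cusp and conditions of maximality}

\begin{lemma}\label{smallg}
Let $T^{-0.15}\le s\le1$ and $g\le T^{1/20}$. The number of quadruples with $\gcd(a,b)=g$ and
\[
|a|\asymp Ts,\qquad|b|\asymp T/s,\qquad|u|,|z|\ll T^2s^2,\qquad|v|\ll T^2s^{-2}
\]
is $\ll T^4\theta(g)$, for a fixed function $\theta$ with $\sum_g\theta(g)<\infty$.
\end{lemma}

\begin{proof}
Divide by $g$ and put $A=T/g$. Above a given coprime pair $(a,b)$, the discriminant is an integral polynomial $D'$ in $u$, $v$ and $t'=t-Q(u,v)$. We must have $g^2\mid D'$. Define a \emph{cell} by
\[
(u,v)=(u_0,v_0)+g(u',v'),\qquad t'\equiv l(u',v')\bmod g^2,
\]
with $l$ affine. On a cell, the bound for $z$ says that $Q(u',v')$ plus an affine function lies within $O(A^{-2})$ of an integer. The point $(u',v')$ runs over a box with sides $O(A^2s^2)$ and $O(A^2s^{-2})$. By the Fej\'er kernel and Lemma \ref{thetasum}, a cell contains $\ll A^2m(a,b)$ tuples, where
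\[
m(a,b)=A^{-2}\sum_{h\le A^2}\bigl(1+\ell(h,a:b)^{-1}\bigr)
\]
and $\ell$ is taken at scale $A$. By \eqref{moment}, $m^{1.005}$ has bounded mean.

The solutions of $g^2\mid D'$ can be covered by $g^4\prod_{p^i\| g}c(p^i)$ cells, where
\begin{equation}\label{cells}
c(p^i)\ll\min\bigl(p^{-ci},\ p^{-2}+p^{-1}\one_{p\mid ab}\bigr).
\end{equation}
Indeed, using constant $l$, we may take for $c(p^i)$ the density of $p^i\mid D'$. The polynomial $D'$ is nonzero modulo $p$, as one sees by setting $u=0$ if $p\nmid a$ and $v=0$ if $p\nmid b$. This gives the first bound in \eqref{cells}, and the second when $p\mid 22ab$.

If $p\nmid22ab$, then $D'$ is a cubic in $t'$ with unit leading coefficient. Its discriminant is nonzero modulo $p$. By homogeneity it is enough to check this at $a=b=u=v=1$, where $D'=-4z^3+8z^2-4z+1$ has discriminant $-176$. So there are $O(p^2)$ zeros modulo $p$ with $\partial D'/\partial t'\ne0$, and $O(p)$ others. When $i=1$, each of the former needs one cell and each of the latter needs $p$. It follows also that $p^2\mid D'$ has density $O(p^{-2})$. This proves \eqref{cells}.

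The count is $\ll T^4$ times the mean of $m\prod c(p^i)$. The condition $d\mid ab$ has density $\ll\tau(d)/d$. H\"older's inequality gives $\theta(g)=\prod_{p^i\|g}C\min(p^{-ci},p^{-1-1/201})$.
\end{proof}

Large values of $g$ are treated pointwise. Let $\sigma\ne1$. Then $y=[\alpha^5/\sigma]\ne0$, since otherwise $\sigma$ would be a fifth power in $K^1$. Fix $\alpha$ with $|y|\le T^{O(1)}$, and let $\alpha'$ run over a disc whose area is $n$ times the covolume. By Lemma \ref{gcd},
\[
\sum_{\alpha'}\log g\ll\sum_{p^i\mid y}(1+np^{-i})\log p\ll\log T+n\log\log T,
\]
and so
\begin{equation}\label{largeg}
\#\{\alpha':g>T^{1/20}\}\ll1+n\,\frac{\log\log T}{\log T}.
\end{equation}

\begin{proposition}\label{cusp}
The number of pairs $(D,\sigma)$ with $|D|\asymp T^4$, $\sigma\ne1$ and
\[
\min(\lambda_1(L_\sigma),\lambda_1(L_{\sigma^2}))\le s
\]
is $\ll T^4s^2+T^{3.96}$. In particular $\sum_{|D|\le X}|\cS(D)|\ll X$.
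\end{proposition}

\begin{proof}
The lattice $L_{\sigma^4}$ is the conjugate of $L_\sigma$. Replacing $\sigma$ by $\sigma^2$ if necessary and dividing dyadically, we may assume that $s\asymp\lambda_1(L_\sigma)\le\lambda_1(L_{\sigma^2})$ and $s\le1$. Let $\alpha$ be a shortest vector, so that $|\sigma^{-1/5}\alpha|\asymp Ts$.

Suppose $s\ge T^{-0.15}$. Let $\sigma^{-2/5}\alpha'$ run over primitive vectors in the disc of radius $CT/s$, with $C$ a large constant. There are $\gg C^2s^{-2}$ of these. As a function of $\alpha'$, $a$ is a linear form and $b$ is a quadratic form. So outside a few thin sectors, $|a|\asymp Ts$ and $|b|\asymp T/s$. In view of \eqref{largeg}, each pair gives $\gg s^{-2}$ quadruples counted by Lemma \ref{smallg}. Hence there are $\ll T^4s^2$ pairs.

Suppose $s<T^{-0.15}$, and write $\alpha^5/\sigma=(x+y\sqrt D)/2$. Then $(x,y,z)$ determines $(D,\sigma)$, and
\[
x^2=4z^5+Dy^2,\qquad0<|z|\ll T^2s^2,\qquad0<|y|\ll T^3s^5 .
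\]
Since $|x|+T^2|y|\asymp(Ts)^5$, for given $y,z$ the integer $x$ lies in $O(1)$ intervals of length $O(y^2/(Ts^5))$. As $\alpha$ is primitive, a common prime factor $p$ of $y$ and $z$ is ramified, with $p\,\|\,z$ and $p^2\,\|\,y$. If $r$ is the product of these primes, then $x$ lies in $\ll T^\epsilon r^2$ classes modulo $y^2$. Summing over $r$, $y$ and $z$ gives $\ll T^\epsilon(T^5s^7+T^4s^2)\ll T^{3.95+\epsilon}$.
\end{proof}

\begin{lemma}\label{conductor}
Restrict $(a/T,b/T,u/T^2,v/T^2,z/T^2)$ to a compact set on which $abzz'D\ne0$. The number of primitive integral tuples with $p^2\mid D$ for some prime $p>P$ is $\ll T^4P^{-1/4}$.
\end{lemma}

\begin{proof}
Write $D=f^2D_0$, with $D_0$ fundamental or $1$. By Lemma \ref{ideals}, each $(\sigma,\fb,\fb')$ accounts for $O(1)$ tuples, since $\alpha,\alpha'$ are primitive vectors in bounded regions. The valuations of $\sigma$ are multiples of $5$ away from $f$. So its class has at most $5^{\omega(f)}|\cS(D_0)|$ values, where $\cS(1)$ is trivial. Given $\sigma$, the lattices are determined away from $f$.

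Let $p^\nu\|f$, and let $O_i$ be the $p$-adic order containing $O_D$ with index $p^i$. Locally $\fb=\kappa O_i$ and $\fb'=\kappa'O_{i'}$, with $v_p(N\kappa)=i$ and $v_p(N\kappa')=i'$. Put $k=\max(i,i')$. The inclusions of Lemma \ref{ideals} say that $p^{-k}\kappa^2\bar\kappa'$ and $p^{-k}\kappa\kappa'^2/\sigma$ lie in $O_k$. Their norms have valuations $2i+i'-2k$ and $i+2i'-2k$.

The order $O_k$ has $\ll(n+1)\min(p^{n/2},p^{\nu-k})$ principal ideals of norm $p^n$. Our two ideals determine $\kappa,\kappa'$ modulo $O_k^\times$ up to $O(1)$ choices. There are then $\ll p^{2k-i-i'}$ choices of $(\fb,\fb')$. For given $i,i'$ the count is therefore
\[
\ll\nu^2\min\bigl(p^{(i+i')/2},\,p^{2\nu-i-i'}\bigr)\le\nu^2p^{2\nu/3}.
\]
Each $D$ thus carries $\ll f^{2/3+\epsilon}|\cS(D_0)|$ tuples. Sum over $D_0$ by Proposition \ref{cusp}, and then over $f>P$.
\end{proof}

\section{Invariant measures}

Fix a multiple $M$ of $10$, a unit $h_0$ of $\Z[1/M]$, and $f_1,f_2\in\Z[1/M]$. In this section $h$ is a positive integer prime to $M$, and $\nu\in\Z/h$. Put $\Lambda_0(h,\nu)=\{(a,b)\in\Z^2:a\equiv\nu b\bmod h\}$ and
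\begin{align*}
P_\nu(j,k)&=\nu^5j^2+5\nu^3jk+5\nu k^2,\\
\cP_\nu(j,k;b_1,b_2)&=P_\nu(j,k)+\nu^2(f_2b_2k-f_1b_1j)-\tfrac15f_2^2\nu^3b_2^2 .
\end{align*}

A \emph{family} assigns to each $\xi\in\A^2$ a Schwartz function $\varphi[\xi]$ on $\A^2$. It vanishes unless every $\xi_p$ is primitive, and otherwise
\[
\varphi[\xi]=\varphi_\infty[\xi_\infty]\otimes\varphi_M[\xi_M]\otimes\bigotimes_{p\nmid M}\one_{\Z_p^2}.
\]
Here $\varphi_\infty$ is smooth and compactly supported in $\xi_\infty\ne0$, and $\varphi_M$ is locally constant in $\xi_M$. \emph{If $f_1=f_2=0$, we require that $\int\varphi_M[\xi_M]\,d\xi_M=0$.} Define
\begin{equation}\label{Fphi}
F_\varphi(h,\nu)=\frac1{\sqrt h}\sum_{(a,b)}\ \sum_{j,k\in\Z[1/M]}\varphi_\infty\Bigl[\frac{(a,b)}{\sqrt h}\Bigr]\Bigl(\frac{(j,k)}{\sqrt h}\Bigr)\,\varphi_M\Bigl[\Bigl(\frac ah,b\Bigr)\Bigr](j,k)\prod_{p\mid h}\psi_p\Bigl(\frac{\cP_\nu(j,k;b,b)}{h_0h}\Bigr),
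\end{equation}
where $(a,b)$ runs over the primitive vectors of $\Lambda_0(h,\nu)$.

\begin{proposition}\label{cancel}
For every family and every fixed $C$,
\[
\sum_{T^2\le h\le CT^2}\Bigl|\sum_{\nu\bmod h}F_\varphi(h,\nu)\Bigr|=o(T^4).
\]
\end{proposition}

\subsection{The homogeneous space}
Let $I=\{i:f_i\ne0\}$. Write elements of $(\Q^2)^I$ as $\eta=(\eta_i)$, and let $b_i$ be the second coordinate of $\eta_i$. Let $N$ be the unipotent group, under pointwise multiplication, of maps
\[
\eta\mapsto\Bigl(\sum_iA_i\eta_i,\ B(\eta)\Bigr)\in\Heis,
\]
with $A_i$ linear and $B$ quadratic. The group $\SL_2$ acts on each $\eta_i$, and $\Sp_4$ acts on $\Heis$. Let $t\in\mathbb G_m$ scale $\eta_1$ by $t^{-2}$ and $\eta_2$ by $t^2$. Form
\[
H=N\rtimes(\mathbb G_m\times\SL_2\times\Mp_4),\qquad\sa(t)=\bigl(t,\ \mathrm{diag}(t^{-1},t),\ m(t)\bigr),
\]
where $m(t)\varphi(j,k)=|t|^3\varphi(t^5j,tk)$. We refer to the exponents of $t$ in the action of $\sa(t)$ as weights. The weights on $\Q^4$ are $\pm1,\pm5$, and those on $\mathfrak{sp}_4$ are $0,\pm2,\pm4,\pm6,\pm10$. The weights $\pm2$ belong to a long root.

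Extend $F_\varphi$ to the adeles by
\[
F_\varphi\bigl(n\cdot(1,g_1,g_2)\bigr)=\sum_{\xi\in\Q^2}\Theta\bigl(n(\xi,\xi)g_2;\ \varphi[\xi g_1]\bigr),
\]
and by left invariance under $\mathbb G_m(\Q)$ and right invariance under a small open subgroup of $\mathbb G_m(\widehat\Z)$ containing the units at primes $p\nmid M$. The sum \eqref{Fphi} is its value at the following point $x(h,\nu)$.
\begin{itemize}
\item At $p\mid h$, take $g_1=\left(\begin{smallmatrix}1&0\\-\nu/h&1\end{smallmatrix}\right)$, and let $n(\eta)g_2$ be multiplication by $\psi_p(\cP_\nu/(h_0h))$.
\item At infinity, take $n=1$ and $g_1=\mathrm{diag}(h^{1/2},h^{-1/2})$, and let $g_2$ be dilation by $\sqrt h$.
\item At the other places take the identity.
\end{itemize}
The vector $\xi$ corresponds to $(a/h,b)$.

Let $S=\{\infty,q_1,q_2,q_3\}$, where the primes $q_i$ do not divide $hM$. Let $K$ be a compact open subgroup of the adelic points of $H$ away from $S$ which fixes $F_\varphi$ and is standard at primes not dividing $M$. Choose $r$ so that $\sa(q_i^r)$ has its components away from $S$ in $K$, and let $\Delta$ be generated by the $q_i^r$. Let $G\subset H(\Q_S)$ be the subgroup whose $\mathbb G_m$ coordinate lies in $\Delta\cdot\prod\Z_{q_i}^\times$. By strong approximation, our points lie in the single $G$-orbit
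\[
Z=H(\Q)\backslash H(\Q)GK/K\cong\Gamma\backslash G,
\]
where $\Gamma$ is a lattice. The space $Z$ projects to a quotient $Z_1$ of $\SL_2(\Q_S)$. We always represent points of $Z$ with $\mathbb G_m$ coordinate a finite unit.

We have $\cP_{t^2\nu}(j,k;b_1,b_2)=\cP_\nu(t^5j,tk;t^{-1}b_1,t^3b_2)$. Conjugating by the rational element $\sa(t)$ therefore gives
\begin{equation}\label{equivariance}
x(h,t^2\nu)=x(h,\nu)\,\sa(t)_S^{-1}\qquad(t\in\Delta).
\end{equation}
Let $\sbb_i=\sa(q_i^r)_\infty\,\sa(q_i^r)_{q_i}$.

\begin{lemma}\label{rigid}
Let $\mu$ be a probability measure on $Z$ which is invariant and ergodic under $\langle\sbb_1,\sbb_2,\sbb_3\rangle$ and projects to Haar measure on $Z_1$. Then either $\mu$ is invariant under $\zeta$, or there is $n_0\in N(\R)$, commuting with $\sa$, such that $\mu n_0$ is invariant under $\SL_2(\R)$.
\end{lemma}

\begin{proof}
We use the following facts on leafwise measures; see \cite[\S\S6--7]{EL10} and, for the relative form, \cite[\S2]{EL18}. Let $U$ be the stable horospherical subgroup of $\sbb=\sbb_1^{\pm1}$. Let $\fh$ be a $\sbb$-stable subalgebra of its Lie algebra, and let $\delta(\fh)$ be the logarithm of the factor by which $\sbb$ contracts volume in $\fh$. Let $\mathcal A$ be an invariant $\sigma$-algebra.
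\begin{itemize}
\item If the conditional measures over $\mathcal A$ have leafwise measures along $U$ carried by $\exp\fh$, then $h(\sbb\mid\mathcal A)\le\delta(\fh)$.
\item If these conditional measures are invariant under $\exp\fh$, then $h(\sbb\mid\mathcal A)\ge\delta(\fh)$.
\end{itemize}

\emph{Step 1: an isometric direction.} Let $\gamma$ run over $\langle\sbb_2,\sbb_3\rangle$. The functions $F\in L^2(\mu)$ with $F\circ\gamma\to F$ as $\gamma_\infty\to1$ form a closed subspace which contains the constants and is stable under absolute values and conjugation. It is therefore $L^2(\cE)$ for a $\sigma$-algebra $\cE$, which is invariant under all the $\sbb_i$. There are $\gamma\to\infty$ with $\gamma_\infty\to1$, and they are mixing on $Z_1$ by the Howe--Moore theorem. Hence $\cE$ is independent of $Z_1$.

Let $F\perp L^2(\cE)$, and consider the closed convex hulls of $\{F\circ\gamma:|\gamma_\infty-1|<\epsilon\}$. By uniform convexity, their elements of least norm converge as $\epsilon\to0$, and the limit lies in $L^2(\cE)$. So the limit is $0$. Composing such averages, we obtain finitely supported probability measures $m_n$, with $\gamma_\infty\to1$ on their supports, whose averaging operators converge strongly to conditional expectation on $\cE$. Pass to a subsequence. Then for all $x$ in a conull set $Z'$, the measures $\int\delta_{x\gamma}\,dm_n(\gamma)$ converge vaguely to the conditional measure $\mu_x$.

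An element $u\in U$ has components only at $\infty$ and $q_1$, so $\gamma^{-1}u\gamma\to u$. Consequently
\begin{equation}\label{generic}
\mu_{xu}=\mu_xu\qquad\text{whenever }x,\,xu\in Z',\quad u\in U\cup U\zeta .
\end{equation}

\emph{Step 2: the stabilizer.} Let $U_x=\{u\in U:\mu_xu\in\{\mu_x,\mu_x\zeta\}\}$. This closed subgroup agrees near the identity with $\exp\fh_x$, where $\fh_x$ is the sum of a real and a $q_1$-adic Lie algebra. Both $U_x$ and $\fh_x$ are equivariant in $x$. Orbits of $\sbb$ in the Grassmannian converge to fixed points. So by Poincar\'e recurrence, $\fh_x$ is spanned by weight vectors. Since $\sbb$ contracts $U$, recurrence also gives $U_x=\exp\fh_x$. By ergodicity $\fh_x=\fh$ is constant. The group $\exp\fh$ has no subgroup of index two, so it preserves almost every $\mu_x$, and hence $\mu$.

\emph{Step 3: entropy.} Let $\cM$ be the compact space of measures of mass at most one on $Z$. Push $\mu$ to $(Z/\zeta)\times\cM$ by $x\mapsto(x,\mu_x)$. Note that $Z/\zeta$ is a quotient of a linear group. By \eqref{generic}, the leafwise measures relative to $\cM$ are carried by $\exp\fh$. Thus $h(\sbb\mid\cM)\le\delta(\fh)$. If $\fh_0$ is the kernel of the projection of $\fh$ to $\mathfrak{sl}_2$, then $h(\sbb\mid\cM\vee Z_1)\ge\delta(\fh_0)$.

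By the Abramov--Rokhlin formula and independence, the difference of these two entropies is the full Haar entropy of $\sbb$ on $Z_1$. Therefore $\fh$ projects onto the whole stable subalgebra of $\mathfrak{sl}_2(\Q_S)$.

\emph{Step 4: the group generated.} Use the real place, for both $\sbb_1$ and $\sbb_1^{-1}$. We find that $\mu$ is invariant under one-parameter groups with generators
\[
e_++c_+e_+'+n_+,\qquad e_-+c_-e_-'+n_-,
\]
of weights $2$ and $-2$. Here $e_\pm$ are the standard nilpotents of $\mathfrak{sl}_2$, $e'_\pm$ are those of the long root $\mathfrak{sl}_2$ in $\mathfrak{sp}_4$, $c_\pm\in\R$, and $n_\pm\in\operatorname{Lie}N(\R)$.

Project the Lie algebra they generate to $\mathfrak{sl}_2\times\mathfrak{sp}_4$. If $c_+c_-=1$, the image is the graph $\mathfrak s$ of an isomorphism onto the long root subalgebra. Otherwise two brackets show that the image contains $\mathfrak s=\mathfrak{sl}_2\times0$. By the equivariant Levi--Malcev theorem \cite{Mo56}, there is $n_0\in N(\R)$ commuting with $\sa$ such that $\mu n_0$ is invariant under $\mathfrak s$. In the first case, the group generated by $\mathfrak s$ contains $\zeta$, because the metaplectic cover does not split over a long root $\SL_2(\R)$.
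\end{proof}

\subsection{Limit measures}
The lattice $\cL(x)=\cL(g_2)$ at $x(h,\nu)$ is commensurable, with bounded indices, to $h^{-1/2}\Lambda(h,\nu)$ after a fixed permutation and scaling of the coordinates. Indeed, $\nabla P_\nu(j,k)\equiv(m,5n)\bmod h$ on $\Lambda(h,\nu)$. Translation by $\sa(s)_\infty$ corresponds to varying the parameter $s$ in the norm.

The sum defining $F_\varphi$ has $O(1)$ terms, so $F_\varphi\ll1+\lambda_1(\cL(x))^{-1}$ by Lemma \ref{weyl}. By Proposition \ref{tail}, $|F_\varphi(h,\nu)|^{1.005}$ has bounded mean. In particular, sets of $h$ of small density contribute little.

Suppose that Proposition \ref{cancel} fails. Then along a sequence of $T$ there are sets of $h$, of positive density, on which the mean of $F_\varphi$ stays away from $0$. We may assume that these $h$ are prime to three fixed large primes $q_i$, and that $\prod_{p\mid h}(1+1/p)$ is bounded. Let $\mu_T$ be the uniform probability measure on the corresponding points $x(h,\nu)$.

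Fix a level $N_0$ composed of primes dividing $Mq_1q_2q_3$, and represent $\nu$ by an integer divisible by $N_0$. In $\Gamma(N_0)\backslash\SL_2(\R)$, the point $x(h,\nu)$ projects to $\mathrm{diag}(h^{1/2},h^{-1/2})\left(\begin{smallmatrix}1&0\\ \nu&1\end{smallmatrix}\right)$. These are $h$ of the $h\prod_{p\mid h}(1+1/p)$ Hecke points of a single double coset. The full sets of Hecke points equidistribute \cite{EO06}. So every limit of the projections to $Z_1$ is bounded by a multiple of Haar measure.

Together with Proposition \ref{tail}, this shows that the $\mu_T$ are tight. Take a limit, and average it over the compact group $\prod\sa(\Z_{q_i}^\times)$, which fixes $F_\varphi$. We obtain a probability measure $\mu$ with
\begin{equation}\label{contradiction}
\int F_\varphi\,d\mu\ne0 .
\end{equation}
By \eqref{equivariance}, it is invariant under the $\sbb_i$. By the ergodicity of Haar measure, $\mu$ and almost all of its ergodic components project to Haar measure on $Z_1$.

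The next lemma is the additional input needed for the cuspidal spectrum.

\begin{lemma}\label{nondeg}
Let $i\in I$. For $\mu$-almost every $x$ the following hold.
\begin{enumerate}
\item No nonzero isotropic subspace of $\R^4$ which is spanned by weight vectors is rational for $\cL(x)$.
\item For no $n_0\in N(\R)$ commuting with $\sa$ is the real component $A_{i,\infty}$ of $xn_0$ rational.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The weights of such a subspace have nonzero sum. If it is rational, then the first minimum of $\cL(x\sa(s)_\infty)$ tends to $0$ as $s\to0$ or as $s\to\infty$. By Proposition \ref{tail}, this minimum is below $\lambda$ with probability $O(\lambda^{1.01})$, uniformly in $s$. So the event is null.

(2) We treat $i=1$. For $i=2$, replace $j$ by $k$ and ask that $a$ rather than $b$ be small. Consider the pairing $B_x(\xi,w)=\psi(J(A_1\xi,w))$ between fixed multiples of the planar lattice of $x$ and of $\cL(x)$. It is well defined on $Z$ and varies continuously. At $x(h,\nu)$ it is given by
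\[
e(\kappa\,b\nu^2j/h),\qquad(a,b)\in\Lambda_0(h,\nu),\quad(j,k,n,m)\in\Lambda(h,\nu),
\]
for a fixed integer $\kappa\ne0$.

A map $A_1$ of weight zero involves only the coordinate $b$. So if (2) fails at $x$, there are $m_0$ and $C$ such that
\begin{equation}\label{degenerate}
|B_x(\xi,w)^{m_0}-1|\le C\,|b|\,|w|\qquad\text{for all }\xi,w,
\end{equation}
with sizes measured in the real coordinates of the lattices. Absorb $m_0$ into $\kappa$. Let $\mathcal K$ be a compact set on which \eqref{degenerate} holds and the planar lattice has no nonzero vector on an axis. The second condition holds almost everywhere. It suffices to show that $\mu(\mathcal K)=0$.

Fix a large prime $p$. Let $h=ph_2$ with $p\nmid h_2$, and fix $\nu\bmod h_2$. We claim that, for a small enough neighbourhood $\mathcal U_p$ of $\mathcal K$, at most six residues $\nu\bmod p$ give a point of $\mathcal U_p$. Call these residues admissible, and suppose there are at least two.

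Write $L_0=\Lambda_0(h_2,\nu)$ and $L=\Lambda(h_2,\nu)$. Given $\epsilon>0$, compactness shows that if $\mathcal U_p$ is small then $L$ has a basis of size $O_p(T)$, and $L_0$ has a basis with $|b|\le\epsilon T$ and $|a|\ll_{p,\epsilon}T$. By \eqref{degenerate}, for each admissible residue the form $\kappa b\nu^2j/h$ agrees modulo $\Z$ on $\Lambda_0(h,\nu)\times\Lambda(h,\nu)$ with a real bilinear form $\gamma_\nu$. The matrix of $\gamma_\nu$ in these bases is $O_p(\epsilon)$. Split
\[
\frac{\kappa b\nu^2j}h\equiv\beta+\frac{\kappa\bar h_2\,b\nu^2j}p\pmod 1,
\]
where $\beta$ has denominator $h_2$ and is independent of $\nu\bmod p$. The last term vanishes when the second argument lies in $pL$. Evaluating on $pL_0\times pL$ and taking $\epsilon$ small shows that $\gamma_\nu=\gamma$ is independent of the residue. The lattices $\Lambda_0(h,\nu)$ of two distinct residues generate $L_0$, so $\beta-\gamma$ vanishes modulo $1$ on $L_0\times pL$.

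Hence there is a single bilinear form $\beta_0$ on $\mathbb F_p^2\times\mathbb F_p^4$ such that every admissible residue satisfies
\[
\beta_0\bigl((\nu,1),w\bigr)=\nu^2j\qquad\text{for }w=(1,0,\nu^3,2\nu^5)\text{ and }w=(0,1,2\nu,5\nu^3).
\]
These equations have degree at most $6$ in $\nu$, and they are not both identities. Indeed, for the first vector the left side has no term in $\nu^2$. When $\nu^2j$ is replaced by $\nu^2k$, an identity for the first vector forces the coefficient of $an$ in $\beta_0$ to vanish. The left side for the second vector then has no term in $\nu^2$. This proves the claim.

Given $P$, all $h$ outside a set of arbitrarily small density are exactly divisible by a prime from a suitable finite set of primes above $P$. Thus $\mu(\mathcal K)\le6/P$ for every $P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cancel}]
We contradict \eqref{contradiction} on almost every ergodic component. If a component is invariant under $\zeta$, its integral vanishes, since $F_\varphi$ is odd under $\zeta$. Otherwise Lemma \ref{rigid} gives a translate $\mu'$ by $n_0$ which is invariant under $\SL_2(\R)$ and the $\sbb_i$. The translate of $F_\varphi$ is attached to another family, which we again call $\varphi$.

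Hold the theta test function at infinity fixed, and vary the weight attached to $\xi_\infty$. The integral against $\mu'$ is then an $\SL_2(\R)$-invariant complex measure on $\R^2\setminus\{0\}$, and so it is a multiple of Lebesgue measure. Therefore $\int F_\varphi\,d\mu'$ is unchanged when $\varphi_\infty[\xi_\infty]$ is replaced by $L^{-2}\varphi_\infty[\xi_\infty/L]$. The resulting functions are $\ll1+\lambda_1(\cL(x))^{-1}$, uniformly in $L\ge1$. By dominated convergence, it suffices to show that they tend to $0$ almost everywhere as $L\to\infty$. If $I$ is empty, this follows from $\int\varphi_M=0$.

Let $i\in I$. The subspace $V(A_{i,\infty})g_{2,\infty}$ is equivariant under the $\sbb$'s, so by Poincar\'e recurrence it is spanned by weight vectors. By Lemma \ref{nondeg}, it is nonzero and not isotropic, $\mu'$-almost everywhere.

If $I=\{1,2\}$, translation by the $\sbb$'s replaces $A_1+A_2$ by a rational multiple of $A_1+t^4A_2$, with $t\in\Delta$. The infinitely many events that $V(A_{1,\infty}+t^4A_{2,\infty})$ is isotropic all have the same probability. By the remark before Lemma \ref{nil}, at most two of them occur at once. So they are null.

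In all cases, $V(\sum_iA_{i,\infty})$ is almost surely not isotropic. Lemma \ref{nil} gives the required limit, once the primitivity of $\xi$ is approximated by congruence conditions.
\end{proof}

\section{Twisted counts of tuples}

Let $M$ be a multiple of $10$, and let $f_1,f_2\in\Z[1/M]$. Let $\Phi_\infty$ be smooth and compactly supported on the real tuples with $ab\ne0$. For $p\mid M$, let $\Phi_p$ be locally constant on $\cY(\Z_p)$. With $l_p$ as in \eqref{Lp}, put
\[
\Sigma(T)=\sum_{\cY(\Z)}\Phi_\infty\Bigl(\frac aT,\frac bT,\frac u{T^2},\frac v{T^2},\frac z{T^2}\Bigr)\prod_{p\mid M}\Phi_p\ \prod_p\psi_p(l_p).
\]

\begin{proposition}\label{count}
If $(f_1,f_2)\ne(0,0)$, then $\Sigma(T)=o(T^4)$. If $f_1=f_2=0$ and $\Phi_5$ is invariant under \eqref{scaling}, then
\[
T^{-4}\Sigma(T)\to\int\Phi_\infty|\Omega|\ \prod_{p\mid M}\int\Phi_p|\Omega|_p\ \prod_{p\nmid M}(1-p^{-2}).
\]
\end{proposition}

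\begin{proof}
\emph{Step 1: Poisson summation.} Fix coprime $a,b$, and apply Poisson summation in $t\in\Q$. This gives
\[
\Sigma(T)=\sum_{a,b}\sum_{h\in\Q}S(h,a,b),\qquad S(h,a,b)=\sum_{(u,v)\in\Q^2}\prod_{\mathfrak v}\phi_{\mathfrak v}(u,v),
\]
where $\phi_{\mathfrak v}$ is the Fourier transform in $t$ of the weight at the place $\mathfrak v$. By \eqref{fibre}, for $p\nmid M$,
\[
\phi_p=\one_{\Z_p}(h)\,\one_{\Z_p^2}(u,v)\,\psi_p\bigl(-hQ^{(p)}+l_p\bigr).
\]
The frequencies $h$ have bounded denominator. At infinity, $\phi_\infty$ is $T^{-2}$ times a smooth function of $(a/T,b/T,h/T^2,u/T^2,v/T^2)$ which decays rapidly in $h/T^2$.

If $f_1=f_2=0$, the terms with $h=0$ give the stated main term. Otherwise they carry an additive character of $u$ or $v$ whose conductor is $\asymp T$. As these variables have length $T^2$, the terms are negligible.

\emph{Step 2: truncation.} Split $u,v$ into classes modulo a fixed power of $M$. For $0<|h|\le RT^2$, apply Lemma \ref{thetasum} and \eqref{moment} at the scale $T\sqrt R$, losing a fixed power of $R$. The rapid decay gives
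\[
\sum_{h\ne0}\sum_{a,b}(1+|h|/T^2)^{10}\,|S(h,a,b)|^{1.005}\ll T^4 .
\]
We may therefore discard large $h$, and any set of triples of small density, at a cost which is an arbitrarily small multiple of $T^4$.

In this way we arrange that $|h|\asymp T^2$ and that $\gcd(h,b)$ has no large prime factor. Enlarge $M$ to contain all the small primes, and arrange also that $v_p(hab)$ is bounded for $p\mid M$. Then $h=h_0h'$, where $h_0$ takes finitely many values in $\Z[1/M]^\times$ and $h'>0$ is prime to $Mb$.

\emph{Step 3: change of polarization.} Put $\nu=a/b$. Perform the following operations at every place. By Poisson summation and the product formula, none of them changes $S(h,a,b)$.
\begin{enumerate}
\item Multiply by $\psi(hQ_a-f_1v/(ab))$.
\item Take the Fourier transform, with kernel $\psi(uu^*+vv^*)$.
\item Substitute $u^*=j/b^3$ and $v^*=(2a^2j+5b^2k)/b^5$, and multiply by $|5/b^6|^{1/2}$.
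\item Multiply by $\psi(\cP_\nu(j,k;b,b)/h)$.
\end{enumerate}
For $p\nmid Mb$ the result is $\one_{\Z_p^2}\,\psi_p(\cP_\nu/h)$, and the phase is trivial unless $p\mid h'$.

Let $p\mid b$ and $p\nmid M$, so that $h$ is a unit at $p$. We have
\[
R:=Q_b-Q_a=\frac{5u^2}{4a^5b}-\frac1{ab^5}\Bigl(v+\frac{b^2u}{2a^2}\Bigr)^2 .
\]
In the coordinates $(j,k)$, the gradient of $R$ is $(2b^2u/a^5-v/a^3,\ -u/a^3)$. This maps $\Z_p^2$ onto itself, and $P_\nu$ takes the value $-R(u,v)$ there. Complete the square and evaluate the two Gauss sums, whose coefficients differ by $-5$ times a square. This gives
\[
\int_{\Z_p^2}\psi_p(-hR+uu^*+vv^*)\,du\,dv=|b|_p^3\Bigl(\frac5p\Bigr)^{v_p(b)}\one_{\Z_p^2}(j,k)\,\psi_p\bigl(-P_\nu(j,k)/h\bigr).
\]
The linear term $(f_2u-f_1v)/(ab)$ translates $(j,k)$ by the $p$-integral vector
\[
(j_0,k_0)=\Bigl(\frac{f_2b^2}a,\ -\frac{f_1b^2}{5a}-\frac{2f_2a}5\Bigr),
\]
and
\[
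P_\nu(j+j_0,k+k_0)=\cP_\nu(j,k;b,b)-2f_1bk-\frac{f_1f_2ab}5+\frac{f_1^2b^3}{5a}.
\]
The last three terms are $p$-integral. So the result at $p$ is $(\frac5p)^{v_p(b)}\one_{\Z_p^2}$. By Hilbert reciprocity, the product of these signs is $\prod_{p\mid M}(b,5)_p$, which we absorb into the factors at $M$.

At $p\mid M$ the result is a Schwartz function of $(j,k)$ which is locally constant in $(h,a,b)$. At infinity it is $T^{-1}$ times a Schwartz function of $(j/T,k/T)$ which depends smoothly on $(a/T,b/T,h/T^2)$. Thus $S(h,a,b)$ is the term $(a,b)$ of \eqref{Fphi}, with modulus $h'$ and $\nu\equiv a/b\bmod h'$. The family depends continuously on $h'/T^2$, and on $h'$ modulo a power of $M$.

Suppose $f_1=f_2=0$. The scaling \eqref{scaling} at $p=5$ preserves $t$, $Q_a$, $\nu$ and $(j,k)$. So the four operations give a function at $5$ which is invariant under $(a,b)\mapsto c(a,b)$ for $c\in\Z_5^\times$. The extra factor $(b,5)_5$ is multiplied by $(\frac c5)$. Hence $\int\varphi_M=0$, as required.

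\emph{Step 4: coprimality.} Our sum runs over coprime pairs in $\Lambda_0(h',\nu)$, whereas \eqref{Fphi} runs over primitive vectors of this lattice. With $M$ now fixed, choose $P'$ large, and adjoin the primitive vectors for which all prime factors of $\gcd(a,b)$ exceed $P'$. For such a vector $d=\gcd(b,h')$ divides $a$, and $(a,b,h')$ leaves $d$ choices of $\nu$. So the number of new terms is
\[
\ll\sum_{d>P'}d\,(T/d)^2(T^2/d)\ll T^4/P'.
\]
By Lemma \ref{weyl} and Proposition \ref{tail}, their contribution is a small multiple of $T^4$. The same is true of the $h'$ divisible by a high power of a prime up to $P'$, which we discard.

Now absorb the primes up to $P'$ into $M$. At these primes $\nu\equiv a/b$ is determined, and the local factors, including coprimality, are locally constant in $(h,a,b)$. Finally, split $h'$ into residue classes and short intervals, on which the family may be taken constant with a small error. Proposition \ref{cancel} shows that what remains is $o(T^4)$.
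\end{proof}

\section{The sieve, and proof of Theorems \ref{main} and \ref{real}}

Fix the sign of $D$. Put $\rho=1$ if $D<0$ and $\rho=5$ if $D>0$. By Proposition \ref{cusp} and a dyadic decomposition, it suffices to prove that
\begin{equation}\label{goal}
T^{-4}\sum_D\sum_{\sigma\in\cS(D)}W(D/T^4)\,F(L_\sigma,L_{\sigma^2})\to\frac{3\rho}{\pi^2}\int W\int F .
\end{equation}
Here $W\ge0$ is smooth and compactly supported on the chosen half-line. The function $F$ is smooth and compactly supported on $\cX^2$, and is invariant under rotations of each lattice if $D<0$. For large $T$ the class $\sigma=1$ does not contribute.

By Lemma \ref{flags}, the real tuples with $abzz'D\neq0$ are covered $5/\rho$ times by the triples $(D,\alpha,\alpha')$ with $\sigma=1$. Choose a smooth compactly supported function $\Psi$ on this set of tuples with $\int\Psi\,d\alpha\,d\alpha'=W(D)$. For large $C$, consider the sum over quadruples
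\[
N_C=\sum F(L_\sigma,L_{\sigma^2})\,\Psi\Bigl(\frac D{T^4},\frac{\sigma^{-1/5}\alpha}{CT},\frac{\sigma^{-2/5}\alpha'}{CT}\Bigr).
\]
Count the primitive vectors in each pair of lattices, uniformly on the support of $F$, and use Proposition \ref{cusp}. This shows that $\zeta(2)^2C^{-4}T^{-4}N_C$ equals the left side of \eqref{goal}, up to an error which tends to $0$ as $C\to\infty$, uniformly in $T$.

We now evaluate $N_C$ for fixed $C$. By \eqref{largeg} and Proposition \ref{cusp}, the quadruples with $g>T^{1/20}$ contribute $O(C^2T^4)+o(T^4)$. By Lemma \ref{smallg}, the rest may be summed over $g$ with dominated convergence.

Fix $g$. The summand is a smooth function of the rescaled real tuple and of $(\vartheta,\vartheta')\in(\R/\Z)^2$. Approximate it uniformly by trigonometric polynomials in $\vartheta,\vartheta'$. By Lemmas \ref{flags} and \ref{gcd}, division by $g$ identifies our quadruples with the primitive integral tuples lying in $\cY_{p,v_p(g)}$ for every $p$. By Lemma \ref{conductor}, the conditions at primes $p>P$ may be dropped with an error $O(T^4P^{-1/4})$.

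Lemma \ref{phase} then turns the Fourier mode $e(f_1\vartheta+f_2\vartheta')$ into a sum of the kind in Proposition \ref{count}, with frequencies $f_1/g$ and $f_2/g$. Every nonzero mode contributes $o(T^4)$. For the zero mode, Lemma \ref{volume} supplies the invariance at $5$, and Proposition \ref{count} gives a product of local volumes. Let $P\to\infty$ and sum over $g$. By Lemma \ref{volume}, the finite places contribute
\[
\prod_p|2|_p^{-1}d_p(1-p^{-2})^2=2\cdot\frac3{\pi^2}\cdot\zeta(2)^{-2}.
\]
The real place contributes
\[
\frac52\cdot\frac\rho5\int F\cdot\Psi(D,\alpha/C,\alpha'/C)\,dD\,d\alpha\,d\vartheta\,d\alpha'\,d\vartheta' .
\]
The measure $d\alpha\,d\vartheta$ is Haar measure on the space of lattices with a marked primitive vector. Folding it back to $\cX$ and counting primitive vectors once more, the last integral is $C^4(\int W\int F+o(1))$ as $C\to\infty$. Hence
\[
\lim_{C\to\infty}\limsup_{T\to\infty}\Bigl|\frac{\zeta(2)^2N_C}{C^4T^4}-\frac{3\rho}{\pi^2}\int W\int F\Bigr|=0,
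\]
which proves \eqref{goal}. Since $|\cD^\pm(X)|\sim3X/\pi^2$, Theorems \ref{main} and \ref{real} follow.\qed

\end{document}
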